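\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathbf D}
\newcommand{\HH}{\mathbf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
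\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Derived CM cycles over Shimura curves\\ and Selmer groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a newform of even weight at least four without complex multiplication, and let $K$ be an imaginary quadratic field satisfying the relaxed Heegner hypothesis. We prove Kolyvagin's non-vanishing conjecture for the CM cycles attached to $f$ and $K$ at every prime $p$ not dividing the level. Nothing is assumed about the size of $p$, its splitting in $K$, ordinarity, or the residual representation. The derived cycles therefore determine the larger eigenspace of the Selmer group and bound the smaller one, whatever the rank.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

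\section{Introduction}

The Euler system of CM cycles attached to a modular form $f$ and an imaginary quadratic field $K$ controls the Selmer group of $f$ over $K$, provided that it is not trivial. Nekov\'a\v r \cite{Nek92}, and Elias and de Vera-Piquero \cite{EdV} under a relaxed Heegner hypothesis, proved that if its bottom class $y_0$ is non-torsion, then the image of the Abel--Jacobi map has rank one and the primary part of the Shafarevich--Tate group is finite. For Heegner points, Kolyvagin \cite{Kol} conjectured that some \emph{derived} class is always non-zero, and showed how the rank is then read off. In this note we prove the higher weight analogue at every prime of good reduction, and so dispense with the hypothesis on $y_0$.

In weight $2$, the conjecture was proved by W.~Zhang \cite{Zha} at ordinary primes under conditions on the residual representation. His theorem has been extended by Sweeting \cite{Swe}, Burungale--Castella--Grossi--Skinner \cite{BCGS} and Lei--Zhao \cite{LZ}, among others. For elliptic curves, a converse theorem in ranks $0$ and $1$ at every prime has been announced by OpenAI \cite{OA}; see also \cite{BT}.

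In weight $k\geq4$, the conjecture was formulated by Masoero \cite{Mas}, who derived structure theorems from it. Longo and Vigni \cite{LV} proved ordinary cases with $k\equiv2 \pmod{2(p-1)}$. For $p>k+1$, building on work of Wang \cite{Wan}, Longo--Pati--Vigni \cite{LPV} treat ordinary primes and Da Ronche \cite{DR} treats non-ordinary primes split in $K$. Both assume an irreducible and suitably ramified residual representation.

\medskip
We now state the result. Let $f=\sum a_nq^n\in S^{\rm new}_{2r+2}(\Gamma_0(N))$, with $r\geq1$, have Hecke field $F$ and root number $\varepsilon$. Let $K$ be an imaginary quadratic field of discriminant $d_K$. We assume that $N=N^+N^-$, where the primes dividing $N^+$ split in $K$ and $N^-$ is a square-free product of an even number of inert primes. We also assume that $f$ has no complex multiplication, which is automatic if $N^->1$. Fix a prime $\wp\mid p$ of $F$. Let $V$ be the self-dual $\wp$-adic representation of $f$ and $T$ a stable lattice. Write $\Sel^\pm$ for the eigenspaces of complex conjugation $c$ on the Bloch--Kato Selmer group $H^1_f(K,V)$.

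Let $\Sigma_1(s)$ be the set of primes $\ell\nmid pNd_K$ whose Frobenius in $K(T/p^s)/\QQ$ is conjugate to $c$, and $\Sigma_j(s)$ the set of products of $j$ distinct such primes. For $m\in\Sigma_j(s)$, the CM cycle of conductor $m$ has a Kolyvagin derivative $P(m)\in H^1(K_m,T)$, where $K_m$ is the ring class field (see \S\ref{s:defs}). The class $P(1)$ is the restriction of $y_0\in H^1(K,T)$. Let $\nu\leq\infty$ be the least $j$ for which there is a constant $C$ with the following property:
\begin{equation}\label{e:nu}
\text{for every $s$ there is $m\in\Sigma_j(s)$ such that $P(m)$ has order $\geq p^{s-C}$ in $H^1(K_m,T/p^s)$.}
\end{equation}
Thus $\nu=0$ means that $y_0$ is non-torsion, and $\nu<\infty$ is a strong form of Kolyvagin's conjecture.

\begin{theorem}\label{main}
Suppose that $p\nmid N$. Then $\nu$ is finite. With $\varepsilon_\nu=(-1)^{\nu+1}\varepsilon$, we have
\[
\dim\Sel^{\varepsilon_\nu}=\nu+1,\qquad \dim\Sel^{-\varepsilon_\nu}\leq\nu,\qquad \dim\Sel^{-\varepsilon_\nu}\equiv\nu\pmod2,
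\]
and $\Sel^{\varepsilon_\nu}$ is spanned by $p$-adic limits of derived classes whose conductors have $\nu$ prime factors.
\end{theorem}

The theorem of \cite{EdV} is the case $\nu=0$, $p\nmid N(2r)!$. Its converse follows, since the Selmer group has odd dimension at least $3$ when $y_0$ is torsion. We allow $p=2$, primes smaller than the weight, Eisenstein primes, non-ordinary primes, and primes inert or ramified in $K$. The conjecture is also expected when $p\mid N$, and we do not prove that case. Our method uses a $p$-adic $L$-function of finite slope without an exceptional zero.

The proof runs as follows. As in \cite{BD,Zha,Nek12,Swe}, we raise the level modulo growing powers of $p$ so as to kill the Selmer group. Borrowing from the lifting method of \cite{Ram,FKP}, we kill the adjoint Selmer group too, which produces newforms $g_n$ converging to $f$. The Cornut--Vatsal method \cite{CV} shows that the anticyclotomic $p$-adic $L$-functions of the $g_n$ have a non-zero limit. If this limit vanished at the trivial character, the functions themselves would have zeros approaching that character. At each such zero a theta lift to $U(2,2)$ is cuspidal, and deforming it as in \cite{BC,SU} yields a Selmer class. The limit of these classes gives a contradiction. The use of a theta lift whose constant terms are toric periods is inspired by \cite{OA}, where the group is $U(3,1)$. Because we need only the location of the zeros, we require no main conjecture, comparison of periods or integral multiplicity one, and hence no residual hypothesis.

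\section{Shimura curves and CM cycles}

This section introduces the CM cycles, compares them as the quaternion algebra varies, and shows that they are not all trivial.

We extend scalars to a finite extension $L/F_\wp$ with ring of integers $\OO$, enlarged when necessary. The cyclotomic character $\chi$ has Hodge--Tate weight $1$, and $\Fr$ denotes an arithmetic Frobenius. For a newform $g$ of weight $2r+2$, trivial character and level prime to $p$, the self-dual representation $V_g$ is pure of weight $-1$ at every place and crystalline at $p$. Its local cohomology therefore vanishes away from $p$, and $H^1_f=H^1_g$ at $p$. By a theorem of Ribet, the Lie algebra of the image of $G_\QQ$ in $\GL(V)$ is reductive and acts absolutely irreducibly on $V$ and $\ad^0V$. We call a family of groups \emph{bounded} if a single power of $p$ kills it. For instance, the groups $H^0(K^{\rm ab},T/p^s)$ are bounded.

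\subsection{General definitions}\label{s:defs}

Fix a prime $\ell_1\nmid 6pN$ split in $K$. Let $Q$ be a square-free product of inert primes not dividing $pN$. We call $Q$ even or odd according to its number of prime factors. Let $B_Q\supset K$ be the quaternion algebra of discriminant $N^-Q$, and consider the algebraic groups $G_Q=B_Q^\times/\QQ^\times\supset\sT=K^\times/\QQ^\times$. An Eichler order of level $N^+$ containing $\OO_K$ defines a level $U_0\subset G_Q(\Af)$. Let $U$ be its principal congruence subgroup of level $\ell_1$.

Let $X_Q$ be the Shimura curve ($Q$ even) or the finite Shimura set ($Q$ odd) of level $U$. The module $M=\mathrm{Sym}^{2r}\OO^2\otimes\det^{-r}$ defines a local system on $X_Q$. Put
\[
H_Q=H^1(X_{Q,\bar\QQ},M(1))/\text{torsion}\quad(Q\text{ even}),\qquad H_Q=\textstyle\bigoplus_{x\in X_Q}M_x\quad(Q\text{ odd}).
\]
The group $U_0/U$, the Hecke operators $T_\ell$ for $\ell\nmid pNQ\ell_1$, and the involutions $w_q$ for $q\mid Q$ act on $H_Q$.

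Let $Q$ be even. Then $H_Q\otimes\bar L$ is a sum of representations $V_g$, with $g$ new at the primes of $Q$, on which $T_\ell=\ell^{-r}a_\ell(g)$ and $w_q=q^{-r}a_q(g)$. When $N^-Q=1$ we use the open curve, which adds an Eisenstein part of weight $2r$. The geometric monodromy contains the image of $\SL_2(\ZZ_p)$ and $r\geq1$, so the geometric $H^0$ and $H^2$ of $M/p^s$, and the torsion in $H^1$, are bounded. A fixed multiple $\AJ$ of the Abel--Jacobi map is thus defined on all zero-cycles with coefficients in $M$.

An element $b\in G_Q(\Af)$ defines a point of $X_Q$, which is a CM point if $Q$ is even. Together with $\mu\in M$ it defines a zero-cycle $[b,\mu]$, and $[bu,\mu]=[b,u_p\mu]$ for $u\in U$. Let $e$ span the $\sT$-invariants in $M$. Put
\[
y_Q(b)=\sum_{u\in U_0/U}[bu,b_p^{-1}e]\quad(Q\text{ odd}),\qquad y_Q(b)=\AJ\Big(\sum_{u\in U_0/U}[bu,b_p^{-1}e]\Big)\quad(Q\text{ even}),
\]
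with representatives $u$ supported at $\ell_1$. Denominators in $b_p^{-1}e$ are tacitly cleared. By Shimura's reciprocity law, $G_K$ acts through left multiplication by $\sT(\Af)$.

Fix a non-zero $U_0/U$-invariant, Hecke- and Galois-equivariant map $\phi_1:H_1\to T$. For inert $\ell$, let $b(\ell)$ be an element of the local maximal order whose norm has valuation $1$, and put $b(m)=\prod_{\ell\mid m}b(\ell)$. The CM cycle in a fibre of the Kuga--Sato variety has a $\sT$-invariant cohomology class, which determines its Abel--Jacobi image. Hence $y_m=\phi_1(y_1(b(m)))$ is the class of \cite{Nek92,EdV} up to a non-zero scalar. This is the normalization we use.

Let $\sigma_\ell$ generate $(\OO_K/\ell)^\times/\mathbb F_\ell^\times$, and let $t$ run over id\`eles representing $\mathrm{Pic}(\OO_K)$. Put
\[
D_\ell=\sum_{i=0}^{\ell}i\sigma_\ell^i,\qquad P_Q(m)=\sum_t t\prod_{\ell\mid m}D_\ell\; y_Q(b(m)),\qquad P(m)=\phi_1(P_1(m)).
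\]
We recall the usual relations \cite{Nek92,EdV}. The norm relation is $\sum_{i=0}^\ell\sigma_\ell^iy_Q(b(m\ell))=T_\ell y_Q(b(m))$. The congruence relation says that $y_Q(b(m\ell))=\Fr\, y_Q(b(m))$ locally at each place above $\ell$. Finally, $cy_m$ is a Galois conjugate of $-\varepsilon y_m$.

Let $\mathcal G=\Gal(K_{p^\infty}/K)$, with torsion subgroup $\Delta$, and let $\Gamma=\mathcal G/\Delta\simeq\ZZ_p$. For $b\in\mathrm{PGL}_2(\QQ_p)$ and a character $\psi$ of $\Gamma$ of finite order, put
\[
y_Q(b,\psi)=\int_{\mathcal G}y_Q(tb)\psi(t)^{-1}dt .
\]
This is a finite sum, with denominator independent of $Q$.

\subsection{Reciprocity laws}

\begin{definition}
Given signs $\epsilon_q$ for $q\mid Q$, a \emph{form of level $Q$ modulo $p^s$} is a Galois-equivariant map $\phi:H_Q\to T/p^s$ if $Q$ is even, and a linear map $\phi:H_Q\to\OO/p^s$ if $Q$ is odd. It is required to be $U_0/U$-invariant and to satisfy $\phi T_\ell=\ell^{-r}a_\ell\phi$ and $\phi w_q=\epsilon_q\phi$.
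\end{definition}

For $\epsilon=\pm1$, fix a surjection $\pr_\epsilon:T\to\OO$ with $\pr_\epsilon c=\epsilon\,\pr_\epsilon$. At $q\in\Sigma_1(s)$ we choose $\Fr$ to act as $c$ on $T/p^s$, and we let $\tau$ be a generator of tame inertia lifting $\sigma_q$. The following is a version of the reciprocity laws of \cite{BD}.

\begin{proposition}\label{p:rec}
Let $\phi$ be a form of level $Q$ modulo $p^s$, let $q\in\Sigma_1(s)$ be prime to $Q$, and let $\epsilon=\pm1$. There is a form $\phi'$ of level $Qq$ modulo $p^s$, with $\epsilon_q=\epsilon$, such that whenever $b_q=1$,
\begin{align}
\phi'(y_{Qq}(b))&=\pr_\epsilon\,\phi\big(y_Q(b)(\Fr^2)\big)&&\text{if $Q$ is even,}\label{e:even}\\
\pr_{-\epsilon}\,\phi'\big(y_{Qq}(b)(\tau)\big)&=C\,\phi(y_Q(b))&&\text{if $Q$ is odd.}\label{e:odd}
\end{align}
Here $C\in\OO$ is non-zero, of valuation independent of $s$, $Q$ and $q$.
\end{proposition}

\begin{proof}
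The geometric descriptions below identify $G_Q$ and $G_{Qq}$ away from $q$, compatibly with $\sT$. They are compatible with raising the level at $p$, and hence with the coefficients $M$.

Let $Q$ be even. The supersingular points of $X_Q$ modulo $q$ are rational over $\mathbb F_{q^2}$ and form the set $X_{Qq}$. Frobenius acts on them as $w_q$, and $[b,\mu]$ reduces to $[b,\mu]$ (cf.\ \cite[\S3]{CV}). So we may take $\phi'(z)=\pr_\epsilon\phi(\AJ(z)(\Fr^2))$.

Let $Q$ be odd. By the \v Cerednik--Drinfeld theorem \cite{BoC}, $X_{Qq}$ has a regular semistable model $\mathcal X$ over $\ZZ_q^{\rm ur}$ whose special fibre $Y$ is a union of projective lines, indexed by two copies of $X_Q$. The operators $\Fr$ and $w_q$ induce the same involution of the dual graph, exchanging the two copies. The cycle $[b,\mu]$ specializes to $[b,\mu]$ in the first copy. Consider the localization sequence
\[
H^2_Y(\mathcal X,M(1))\to H^2(Y,M(1))\to H^2(X_{Qq,\QQ_q^{\rm ur}},M(1))\to H^3_Y(\mathcal X,M(1)).
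\]
The first two terms are $H_Q^{\oplus2}$, and the map between them is the intersection matrix $\left(\begin{smallmatrix}-q-1&T_q\\T_q&-q-1\end{smallmatrix}\right)$. Thus $(\phi,\epsilon\phi)$ is defined on its cokernel, on which $\Fr\,w_q=1$. By duality the last term is the first homology of the graph twisted by $-1$, on which $\Fr\,w_q=q^{-1}$. Hence $\lambda=(\phi,\epsilon\phi)\circ(\Fr\,w_q-q^{-1})$ is defined on the third term, and equals $2\phi$ on CM cycles.

Restrict $\lambda$ to the inertia cohomology of $H^1$, and identify the latter with the coinvariants by evaluating at $\tau$. After multiplying by a constant we obtain $\lambda:H_{Qq}\to\OO/p^s$. It has the required Hecke eigenvalues, it satisfies $\lambda\Fr=\epsilon q\lambda=-\epsilon\lambda$, and \eqref{e:odd} holds with $\lambda$ in place of $\pr_{-\epsilon}\phi'$.

It remains to make $\lambda$ equivariant. The image of $\OO[G_\QQ]$ in $\End(T)$ contains $p^a\End(T)$ for some $a$. Fix $x_1,\dots,x_4\in\OO[G_\QQ]$ with $d=\det(\mathrm{tr}(x_ix_j|V))\neq0$. The traces of the $V_g$ define a trace $\mathrm t$ with values in the Hecke algebra of $H_{Qq}$, and $\lambda\circ\mathrm t(x)=\mathrm{tr}(x|V)\lambda$ by Chebotarev's theorem. Cramer's rule expresses $\det(\mathrm t(x_ix_j))\,x$, as an operator on $H_{Qq}$, linearly in the $\mathrm t(xx_i)$. So $d\lambda(xh)$ depends only on $h$ and the image of $x$ in $\End(T/p^s)$.

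Write $1-\epsilon c=v_0\otimes\pr_{-\epsilon}$ with $v_0\in T$, and define $\phi'$ by
\[
l(\phi'(h))=d\lambda\big((p^av_0\otimes l)h\big)\qquad(l\in T^\vee).
\]
This map is Galois-equivariant, and $\pr_{-\epsilon}\phi'=dp^a\lambda\circ(1-\epsilon\Fr)=2dp^a\lambda$.
\end{proof}

\subsection{Non-vanishing in the anticyclotomic tower}

The next proof follows Cornut and Vatsal. The congruence subgroup property takes the place of Ihara's lemma.

\begin{proposition}\label{p:CV}
There are $b_0\in\mathrm{PGL}_2(\QQ_p)$ and a character $\psi_0$ of $\Gamma$ of finite order, with $\psi_0^2\neq1$, such that $\phi_1(y_1(b_0,\psi_0))$ is non-torsion.
\end{proposition}

\begin{proof}
Suppose not. The image $\mathcal G_0$ of $\sT(\Af^p)$ in $\mathcal G$ is countable, and $\Delta_0=\Delta\cap\mathcal G_0$ is the product of the groups of order $2$ generated by uniformizers at the ramified primes other than $p$. Choose a square $\gamma\in\mathcal G$ outside $\Delta\mathcal G_0$. By Fourier inversion, $\sum_{\delta\in\Delta}\phi_1(y_1(\gamma\delta b)-y_1(\delta b))$ is torsion for all $b\in\mathrm{PGL}_2(\QQ_p)$.

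The sum $\phi'$ of the Hecke translates of $\phi_1$ by $\Delta_0$ lives on a Shimura curve $X'$ of deeper level. It is non-zero, because in an infinite-dimensional irreducible representation of $\mathrm{PGL}_2(\QQ_\ell)$ the spherical vectors of two adjacent vertices are independent. Below we freely multiply $\phi'$ by constants independent of $b$, $s$ and $q$. As torsion is bounded, we obtain
\begin{equation}\label{e:rel}
\textstyle\sum_i\pm\phi'(\AJ[t_ib,\mu])=0\qquad\text{for all }\mu\in M\cap L\,b^{-1}e,
\end{equation}
where the $t_i\in\sT(\Af)$ are distinct modulo $\sT(\QQ)\sT(\Af^p)$. Let $X^0$ be the geometric component of $X'$ containing the point $t_1$.

\emph{Step 1.} Fix $s$ and $q\in\Sigma_1(s)$. For a supersingular point $x\in G_q(\Af)$, put $\Psi(x,\mu)=\phi'(\AJ[x,\mu])(\Fr^2)\in T/p^s$. Let $u(z)$ be a one-parameter unipotent subgroup of $\SL_2(\QQ_p)$ not normalized by $\sT$. As $|z|\to\infty$, the line through $u(z)^{-1}e$ tends to the line through a primitive highest weight vector $e_0$. So \eqref{e:rel} gives $\sum_i\pm\Psi(t_iu(z),e_0)=0$ for large $|z|$.

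By strong approximation, the $\SL_2(\QQ_p)$-orbit of $t_i$ is the image of $t_iB_q^1(\Af)$, where $B^1_q$ is the group of elements of norm one. It is the quotient of $\SL_2(\QQ_p)$ by a cocompact lattice with commensurator $t_{i,p}^{-1}G_q(\QQ)t_{i,p}$. Ratner's theorem \cite[\S2.7]{CV} says that $(t_iu(z))_i$ is equidistributed in the product of these orbits, unless some $u(z)$ conjugates one lattice to a group commensurable with another. That would mean $u(z)\in t_{i,p}^{-1}G_q(\QQ)t_{j,p}$ with $i\neq j$. These sets are countable and do not contain $1$, so we can choose $u$ to avoid them.

It follows that $\Psi(\cdot,e_0)$ is constant on the orbit of $t_1$. Hence $\Psi(\cdot,(k-1)e_0)=0$ there for $k\in\SL_2(\ZZ_p)$. These vectors span a submodule of $M$ of fixed finite index. So we may assume that $\Psi$ vanishes at all supersingular points of $X^0$.

\emph{Step 2.} Let $\mathcal N=\Hom(M,T/p^s)$. By duality, $\phi'$ gives an $\mathcal N$-torsor $\xi$ on $X^0_{\mathbb F_{q^2}}$ whose Frobenius at a supersingular point $x$ is $\Psi(x,\cdot)=0$. We now argue as Ihara does \cite{Iha}. Let $\mathsf f$ be the $q$-Frobenius morphism. The curve with added $\Gamma_0(q)$-structure reduces to two copies of $X'$ crossing at the supersingular points, and its two projections $(\pi_1,\pi_2)$ are $(1,\mathsf f)$ on one copy and $(\mathsf f,1)$ on the other. The canonical isomorphism $\xi\simeq(\mathsf f^2)^*\xi$ is the identity at the crossings, so it glues with the identity of $\mathsf f^*\xi$ to give $\pi_1^*\xi\simeq\pi_2^*\mathsf f^*\xi$.

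This equality of geometric classes passes to the generic fibre. The $\{q\}$-arithmetic group is the amalgam of two vertex stabilizers along an edge stabilizer. By the Mayer--Vietoris sequence, the class $\xi\in H^1(\Lambda,\mathcal N)$ therefore extends to a $\{q\}$-congruence subgroup of $B_1^1(\QQ)$. Here $\Lambda\subset B_1^1(\QQ)$ is the congruence subgroup attached to $X^0$, and the class does not depend on $q$.

\emph{Step 3.} The class $\xi$ restricts to a homomorphism from the congruence kernel of $B_1^1$ to $\mathcal N$. It is invariant under an open subgroup of $B_1^1(\Af)$, and by Step 2 under $\SL_2(\QQ_q)$ for every $q\in\Sigma=\Sigma_1(s)$. Pushing out the arithmetic completion along it gives a central extension by $\mathcal N$ of an open subgroup $\mathcal K=B^1_1(\mathbb A_\Sigma)\times U'$, split over the rational points of $\mathcal K$.

By Moore's theorem, $H^2(\SL_2(\QQ_q),\mathcal N)=\Hom(\mu(\QQ_q),\mathcal N)$, and this is killed by $2$ since $q\equiv-1\pmod{p^s}$. The groups $\SL_2(\QQ_q)$, and almost all $\SL_2(\ZZ_q)$, are perfect. So twice our extension splits continuously once $U'$ is small. Comparing the two splittings, we see that $2\xi$ agrees on a congruence subgroup with a homomorphism defined on a $\Sigma$-congruence subgroup.

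Prasad and Rapinchuk \cite[Theorem B]{PR} prove that the $\Sigma$-congruence kernel of $B_1^1$ is trivial when $\Sigma$ contains almost all primes of a Chebotarev class and no prime ramified in $B_1$. (Their hypothesis, the Margulis--Platonov conjecture, is known for quaternion algebras.) Hence $2\xi$ comes from the closure of $\Lambda$ in $B_1^1(\Af)$. The $H^1$ of this closure is bounded as $s$ varies, because $H^i(\SL_2(\ZZ_p),\mathcal N)$ is bounded for $i=0,1$. Letting $s\to\infty$, we find that $\phi'$ vanishes on $X^0$. Since $G_\QQ$ permutes the components transitively, $\phi'=0$, a contradiction.
\end{proof}

\section{The Selmer groups}

We now choose the primes at which to raise the level. To discard bounded errors we use Sweeting's ultraprimes \cite{Swe}.

\subsection{Ultraprimes}

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. Limits, and the phrase ``for most $n$'', refer to $\mathcal U$. We write $s_n$ for any sequence tending to infinity. An \emph{ultraprime} is a sequence $\fl=(\ell_n)$ with $\ell_n\in\Sigma_1(s_n)$, taken up to equality for most $n$. Finite sets $\fa$ of ultraprimes are written multiplicatively, and $\fa_n$ is the product of their $n$-th terms. For a representation $W$ unramified outside $pNd_K$, with lattice $W_0$, put
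\[
\HH^1(W)=\varinjlim_{\fa}\;L\otimes\varprojlim_s\prod\nolimits_{\mathcal U}H^1\big(\ZZ[1/pNd_K\ell_1\fa_n],W_0/p^s\big).
\]
Local cohomology at an ultraprime is defined in the same way. For fixed $\fa$ and $s$, the orders of the groups in the ultraproduct are bounded in $n$. So Poitou--Tate duality and the Greenberg--Wiles formula pass to the limit. A multiple of any class is represented by cocycles $x_n$ modulo $p^{s_n}$, and so gives a cocycle $(\sigma_n)\mapsto\lim x_n(\sigma_n)$ on $\prod_nG_\QQ$.

Put $V^+=V$, and let $V^-$ be its twist by the quadratic character of $K$.

\begin{lemma}\label{l:cheb}
Let $x_i\in\HH^1(W_i)$ be finitely many classes, where each $W_i$ is one of $V^\pm$, $V\otimes\Ind\psi_0$, $\ad^0V$, $\ad^0V(1)$. Assume that classes belonging to the same representation are linearly independent. As $\fl$ varies outside any finite set, the localizations $(x_i(\Fr))_i$ are Zariski dense in $\prod_iW_i/(c-1)W_i$.
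\end{lemma}

\begin{proof}
The listed representations are absolutely irreducible and pairwise non-isomorphic. Let $G'\subset G_K$ be their common kernel. Then $H^1(G_\QQ/G',W_i)=0$, since the Lie algebra is reductive and acts semisimply without invariants. So the classes remain independent on $\prod_nG'$, where they are equivariant homomorphisms. The image of $\prod_nG'$ in $\prod_iW_i$ is thus a subgroup which spans, and such a subgroup is Zariski dense. Given $(h_n)\in\prod_nG'$, choose $\ell_n$ with Frobenius $h_nc$ in the finite extension cut out by $K$, the $W_{i,0}/p^n$ and the $n$-th cocycles. Then $x_i(\Fr)=x_i(h)+x_i(c)$.
\end{proof}

In particular, finitely many non-vanishing conditions on localizations can be imposed at once.

Over $K$, a local class at $\fl$ with values in $V$ is a pair $(x(\Fr^2),x(\tau))$. It belongs to $V^\epsilon$ when $x(\Fr^2)\in V^{c=\epsilon}$ and $x(\tau)\in V^{c=-\epsilon}$. Under the Tate pairing, the local cohomology of $V^\epsilon$ is a hyperbolic plane. Its two isotropic lines are the \emph{unramified} line $x(\tau)=0$ and the \emph{transverse} line $x(\Fr^2)=0$. Let $\Sel^\epsilon(\fa)\subset\HH^1(V^\epsilon)$ consist of the classes which are crystalline at $p$, transverse at $\fa$ and unramified at the other ultraprimes. For empty $\fa$ this is $\Sel^\epsilon$.

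\begin{lemma}\label{l:step}
Let $\fl\notin\fa$. The classes satisfying the conditions of $\Sel^\epsilon(\fa)$ away from $\fl$ localize onto one of the two isotropic lines at $\fl$. Hence $\dim\Sel^\epsilon(\fa\fl)=\dim\Sel^\epsilon(\fa)\pm1$, with the minus sign exactly when $\Sel^\epsilon(\fa)$ has non-zero localization at $\fl$.
\end{lemma}

\begin{proof}
The other local conditions are self-dual, so by Poitou--Tate duality the image is its own annihilator.
\end{proof}

\subsection{Choice of the level}

A \emph{chain} $\fQ$ is a finite ordered set of ultraprimes, each with a sign. We write $\fQ^\epsilon$ for the subset of sign $\epsilon$. Starting from $\phi_1$, Proposition \ref{p:rec} gives forms $\phi_{\fQ,n}$ of level $\fQ_n$ modulo $p^{s_n}$. Put
\[
y_\fQ(b,\psi)=\lim\phi_{\fQ,n}(y_{\fQ_n}(b,\psi)).
\]
This lies in $L$ if $\fQ$ is odd. If $\fQ$ is even it lies in $\HH^1(V\otimes\Ind\psi)$, because restriction to a ring class field has bounded kernel and bounded cokernel in the invariants.

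Let $\fq$ have sign $\epsilon$. In the local cohomology of $\ad^0V$ at $\fq$, the image of the cohomology of $\Hom(V^{c=\epsilon},V^{c=-\epsilon})$ is a ramified line $\mathcal S_\fq$. Let $\Sel^{\ad}(\fQ)$ be defined by the lines $\mathcal S_\fq$ for $\fq\in\fQ$, the Bloch--Kato conditions at rational primes, and the unramified condition at other ultraprimes. Each local condition has dimension $\dim H^0$, apart from an excess of $1$ at $p$ and a deficit of $1$ at infinity. So $\Sel^{\ad}(\fQ)$ and its dual Selmer group have the same dimension $d(\fQ)$.

\begin{proposition}\label{p:chain}
There is a non-empty chain $\fQ$ such that
\[
\Sel^+(\fQ^+)=\Sel^-(\fQ^-)=0,\qquad\Sel^{\ad}(\fQ)=0,\qquad y_\fQ(b_0,\psi_0)\neq0.
\]
\end{proposition}

\begin{proof}
The last property holds for the empty chain by Proposition \ref{p:CV}. Suppose that it holds for $\fQ$, and append $\fq$ with sign $\epsilon$. If $\fQ$ is odd, the property persists by \eqref{e:odd}. If $\fQ$ is even, it persists by \eqref{e:even} under one non-vanishing condition at $\fq$.

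The unramified classes of $\ad^0V$ at $\fq$ form a line; let $u_\fq$ be a coordinate on it. Let $u_\fq^*$ be the non-zero linear form on the unramified classes of $\ad^0V(1)$ given by pairing with a generator of $\mathcal S_\fq$. Call $\fq$ \emph{generic} for $\fQ$ if it preserves the last property and if each of the following maps is non-zero unless its source is zero: localization on $\Sel^\epsilon(\fQ^\epsilon)$, the form $u_\fq$ on $\Sel^{\ad}(\fQ)$, and the form $u_\fq^*$ on the dual group. Generic ultraprimes exist by Lemma \ref{l:cheb}.

Let $\fq$ be generic. If $d(\fQ)>0$, global reciprocity shows that $\Sel^{\ad}(\fQ\fq)$ is unramified at $\fq$. It is then the kernel of $u_\fq$, so $d$ drops by one. If $d(\fQ)=0$, then $d(\fQ\fq)\leq1$. Using Lemma \ref{l:step}, we reach a non-empty chain with $d(\fQ)=0$ and $\dim\Sel^+(\fQ^+)+\dim\Sel^-(\fQ^-)\leq1$. If this sum is $0$ we are done. Otherwise let $\epsilon$ be the sign of the non-zero group. It suffices to append one or three generic ultraprimes of sign $\epsilon$ and return to $d=0$.

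Choose $\fq_1,\fq_2,\fq_3$ of sign $\epsilon$ successively, each generic for $\fQ$ and for $\fQ$ followed by its predecessors. Since $d(\fQ)=0$, there is a unique class $x_j$ which satisfies the conditions of $\Sel^{\ad}(\fQ)$ away from $\fq_j$ and whose localization at $\fq_j$ is the chosen generator of $\mathcal S_{\fq_j}$ plus an unramified class. Let $A_{ij}$ be the unramified coordinate of $x_j$ at $\fq_i$. Appending a subset of the $\fq_j$ gives $d=0$ exactly when the corresponding principal minor of $A$ is non-zero.

Relaxing the dual Selmer group at $\fq_i$ gives a line of classes ramified there. By reciprocity it has a generator $x_i^*$ with $A_{ij}=u^*_{\fq_j}(x_i^*)$ for $j\neq i$. Lemma \ref{l:cheb} therefore lets us choose $\fq_2$ with $A_{12}\neq0$, and then $\fq_3$ with $A_{12}A_{23}A_{31}+A_{13}A_{21}A_{32}\neq0$. Then either some $A_{jj}$ is non-zero, or $\det A\neq0$.
\end{proof}

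\section{The Euler system}

Each chain carries its own system of derived classes. We record their local behaviour, and then show that non-triviality descends along the chain.

\subsection{Kolyvagin cohomology classes}

Let $\fm$ be a finite set of ultraprimes disjoint from $\fQ$, and put
\[
\kappa_\fQ(\fm)=\lim\phi_{\fQ,n}(P_{\fQ_n}(\fm_n)).
\]
For odd $\fQ$ this is an element of $L$. For even $\fQ$, the norm relation and the identity $(\sigma_\ell-1)D_\ell=\ell+1-\sum\sigma_\ell^i$ show that the terms are $G_K$-invariant modulo $p^{s_n}$. They descend to $K$ up to bounded error, and so $\kappa_\fQ(\fm)$ has components $\kappa^\pm_\fQ(\fm)\in\HH^1(V^\pm)$.

We omit $\fQ$ when it is empty. The action of $c$ on $y_m$ gives $\kappa(\fm)=\kappa^\epsilon(\fm)$ with $\epsilon=(-1)^{|\fm|+1}\varepsilon$. Moreover
\begin{equation}\label{e:nu2}
\nu=\min\{|\fm|:\kappa(\fm)\neq0\}.
\end{equation}
Indeed, a non-torsion element of a finitely generated $\OO$-module has order at least $p^{s-C}$ modulo $p^s$, so $\kappa(\fm)\neq0$ implies \eqref{e:nu} with $j=|\fm|$. Conversely, let $\fm_n\in\Sigma_j(n)$ be as in \eqref{e:nu}, and suppose $\kappa(\fm)=0$. Then there is $a$ such that, for each $i$ and most $n$, the class $p^aP(\fm_n)$ vanishes modulo $p^i$. Its order modulo $p^n$ is then at most $p^{n-i}$, which is false for $i>a+C$.

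\begin{proposition}\label{p:kol}
Let $\fQ$ be even. Then $\kappa_\fQ^\epsilon(\fm)\in\Sel^\epsilon(\fQ^\epsilon\fm)$. At $\fl\notin\fQ\fm$ we have
\begin{equation}\label{e:fs}
\kappa_\fQ(\fm\fl)(\tau)=c\,\kappa_\fQ(\fm)(\Fr^2).
\end{equation}
\end{proposition}

\begin{proof}
We work with the $n$-th terms $Q,m,\ell,q,\phi$.

Abel--Jacobi classes are crystalline above $p$ \cite[Theorem 3.1]{Nek00}, and $K_m/K$ is unramified there. Inducing from this unramified extension, we see that the extension of $\OO/p^s$ by $T/p^s$ given by a fixed multiple of $\kappa_\fQ(\fm)$ is a subquotient of a lattice in a crystalline representation with weights in $[-r,r+1]$. By Liu's theorem \cite{Liu}, a representation with this property for all $s$ is crystalline.

Let $q\mid Q$. Locally at $q$, the module $H_Q$ has a saturated submodule $H'$ on which $\Fr=\epsilon_qq$, with unramified quotient on which $\Fr=\epsilon_q$. Over the completion of $K$, the $H^1$ of $H_Q$ is torsion and that of $H_Q/H'$ is torsion-free. So every local class comes from $H'$. As $q$ splits completely in $K_m/K$, both coordinates of $\kappa_\fQ(\fm)$ at $\fq$ lie in $V^{c=-\epsilon_q}$. This is the transverse condition in sign $\epsilon_q$ and the unramified condition in sign $-\epsilon_q$.

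Finally put $E=K_{m\ell_1}$ and $E'=K_{m\ell\ell_1}$, so that $\Gal(E'/E)$ is generated by $\tau$ and has order $\ell+1$. Apply the operator defining $P_Q(m)$ to $y_Q(b(m))$ and to $y_Q(b(m\ell))$. Represent the results by cocycles $x$ over $E$ and $x'$ over $E'$. By weights, both are unramified above $\ell$, and $\Fr^2-1$ is injective on $H_Q$. The norm and congruence relations read
\[
\textstyle\sum_i\tau^ix'=T_\ell x+\partial a,\qquad x'(\Fr^2)=\Fr\,x(\Fr^2)+(\Fr^2-1)a',
\]
with $a,a'\in H_Q$. Evaluating the first at $\Fr^2$ and using $T_\ell=\Fr+\ell\Fr^{-1}$ gives
\[
a=\ell\Fr^{-1}x(\Fr^2)+(\ell+1)a'.
\]
Up to a bounded multiple, $\phi(D_\ell x')$ extends to a cocycle $k$ over $K$. On $G_{E'}$ we have $\partial(k(\tau))=(\tau-1)k=-\partial\phi(a)$. So $k(\tau)=-\phi(a)$ up to bounded error, which is \eqref{e:fs}. Also $k(\Fr^2)=\frac12\ell(\ell+1)\phi(x'(\Fr^2))\to0$. This gives the transverse condition at $\fl$, and likewise at each element of $\fm$.
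\end{proof}

\subsection{Lowering the level}

The following argument is adapted from Kolyvagin \cite{Kol} and Zhang \cite{Zha}.

\begin{lemma}\label{l:base}
Let $\fQ$ be even and $\kappa^\epsilon_\fQ(\fm)\neq0$. Put $\fa=\fQ^{-\epsilon}\fm$. Then $\Sel^{-\epsilon}(\fa)=0$, and there is $\fl$ such that $\kappa_\fQ^{-\epsilon}(\fm\fl)$ has non-zero localization at every element of $\fa\fl$.
\end{lemma}

\begin{proof}
For each $\mathfrak v\in\fa$, Lemma \ref{l:step} gives a non-zero class $x_{\mathfrak v}$ satisfying the conditions of $\Sel^{-\epsilon}(\fa)$ away from $\mathfrak v$. Choose $\fl$ at which $\kappa_\fQ^\epsilon(\fm)$ and all the $x_{\mathfrak v}$ have non-zero localization. By \eqref{e:fs}, $\kappa^{-\epsilon}_\fQ(\fm\fl)$ is ramified at $\fl$, so it pairs non-trivially with $x_{\mathfrak v}$ there. By global reciprocity it also does so at $\mathfrak v$. The same argument, applied to a non-zero element of $\Sel^{-\epsilon}(\fa)$, would contradict reciprocity.
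\end{proof}

\begin{proposition}\label{p:desc}
If $y_\fQ(1,\mathbf 1)\neq0$ for some odd chain $\fQ$, then $\nu<\infty$.
\end{proposition}

\begin{proof}
By hypothesis $\kappa_\fQ(\emptyset)\neq0$. In view of \eqref{e:nu2}, it suffices to show that if the system $\kappa_{\fQ'\fq}$ is non-zero, then so is $\kappa_{\fQ'}$. For even $\fQ'$ this follows from \eqref{e:even}, since the primes in $\fq$ split completely in our ring class fields. Let $\fQ'$ be odd and let $\epsilon$ be the sign of $\fq$. By Lemma \ref{l:base}, the system $\kappa_{\fQ'\fq}$ has non-zero components of both signs. Applying the lemma to a component of sign $-\epsilon$ gives a class of sign $\epsilon$ with non-zero localization at $\fq$. Being transverse, it is ramified there. Now use \eqref{e:odd}.
\end{proof}

\section{Newforms congruent to $f$}

We fix a chain $\fQ$ as in Proposition \ref{p:chain}, and use the vanishing of its adjoint Selmer group to lift the forms $\phi_n=\phi_{\fQ,n}$ to characteristic zero.

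\begin{proposition}\label{p:lift}
For most $n$ there is a newform $g_n\in S_{2r+2}(\Gamma_0(N\fQ_n))$ with coefficients in $\OO$ and $a_q(g_n)=\epsilon_qq^r$ for $q\mid\fQ_n$, such that $V_{g_n}$ has a lattice $T_n$ with $T_n/p^{s_n}\simeq T/p^{s_n}$. If $\fQ$ is odd, there is a $U_0/U$-invariant eigenform $\tilde\phi_n:H_{\fQ_n}\to\OO$ belonging to $g_n$, with $\tilde\phi_n\equiv C_n\phi_n\pmod{p^{s_n}}$ and $\lim C_n\neq0$.
\end{proposition}

\begin{proof}
A fixed multiple of $\phi_n$ factors through the largest torsion-free quotient of $H_{\fQ_n}$ on which $U_0/U$ acts trivially and $w_q=\epsilon_q$. The $\phi_n$ do not tend to zero, because $y_\fQ(b_0,\psi_0)\neq0$. So the eigenvalues of $f$ define a homomorphism $\mathbb T_n\to\OO/p^{s_n}$ on a local factor $\mathbb T_n$ of the Hecke algebra of this quotient. Let $\mathcal A_n$ be the image of $\mathbb T_n[G_\QQ]$ in $\prod_g\End(V_g)$, where $g$ runs over the newforms belonging to $\mathbb T_n$.

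The kernel of the semisimplified residual representation of $f$ acts on $\prod V_g$ through a pro-$p$ group, and the number of ramified primes is bounded. So the image of $G_\QQ$ has a number of topological generators independent of $n$. By the Cayley--Hamilton identity, the ordered products of distinct generators span $\mathcal A_n$ over $\mathbb T_n$, and their traces generate $\mathbb T_n$. Subtracting the traces on $V$, we get $\mathbb T_n=\OO[[X_1,\dots,X_k]]/J_n$ with $k$ fixed, and the constant terms of $J_n$ tend to $0$.

Let $J\subset(X_1,\dots,X_k)$ be the ideal of limits of elements of the $J_n$. Put $\mathbb T=\OO[[X]]/J$ and $\mathcal A=\varprojlim_i\prod_{\mathcal U}\mathcal A_n/(p,X)^i$, which is a finite $\mathbb T$-algebra.

We claim that $\mathbb T[1/p]$ has no tangent vector at $X=0$. Suppose that it surjects onto $L[\iota]$, with $\iota^2=0$, at this point. As $V$ is absolutely irreducible, the Nyssen--Rouquier theorem identifies the Cayley--Hamilton algebra $\mathcal A\otimes_{\mathbb T}L[\iota]$ with $M_2(L[\iota])$. We obtain a deformation of $V$ over $\prod_nG_\QQ$ with determinant $\chi$ and non-constant trace. Each finite quotient of the image of $\mathcal A$ is a quotient of $\mathcal A_n$ for most $n$. Hence the deformation defines a non-zero class in $\HH^1(\ad^0V)$, and by Liu's theorem it is crystalline at $p$. At the other rational primes there is no condition, by purity. At $\fq\in\fQ$, the relations
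\[
\mathrm{tr}\,\Fr=\epsilon_q(1+q),\qquad(\Fr-\epsilon_qq)(\tau-1)=0
\]
hold in $\mathcal A_n$ and pass to the limit. The first lets us conjugate $\Fr$ to $c$, and the second then places the class in $\mathcal S_\fq$. This contradicts $\Sel^{\ad}(\fQ)=0$.

So $J$ contains $k$ series whose Jacobian determinant at $0$ is non-zero. Write them as limits of series $h_{i,n}\in J_n$. By Hensel's lemma, the $h_{i,n}$ have a common zero $z_n\in\OO^k$ with $z_n\to0$. Write $h_{i,n}=\sum_jc_{ij}(X_j-z_{n,j})$ and put $e_n=\det(c_{ij})$. Then $e_n(X_j-z_{n,j})=0$ in $\mathbb T_n$, and $e_n(0)$ has a non-zero limit. Thus $e_n\neq0$ in $\mathbb T_n$, since its image in $\OO/p^{s_n}$ is non-zero. As $\mathbb T_n$ is torsion-free, $z_n$ is a point of $\mathbb T_n$. Let $g_n$ be the corresponding newform.

The traces of $V_{g_n}$ converge uniformly to those of $V$. Since $V$ is absolutely irreducible, the representations converge uniformly in suitable bases. This gives the lattices $T_n$. It also shows that the conductor of $g_n$ is at least that of $f$ at each prime of $N^+$, so the level is exactly $N\fQ_n$. If $\fQ$ is odd, lift the multiple of $\phi_n$ to an $\OO$-valued linear form on the localized quotient, and compose with $e_n$.
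\end{proof}

\section{Theta series and zeros of $p$-adic $L$-functions}

In this section the level is fixed, and we construct a Selmer class from a zero of an anticyclotomic $p$-adic $L$-function. Class field theory sends uniformizers to geometric Frobenius elements. We write $\DD(\cdot)$ for the $(\varphi,\Gamma)$-module over the Robba ring $\RR$. A non-zero map $\RR(\delta)\to\RR(\delta')$ exists only if $\delta/\delta'$ is a \emph{monomial}, that is, a product of non-negative powers of embeddings. In families, cohomology is computed by perfect complexes compatible with base change, so the existence of a non-zero map is a Zariski closed condition. Both facts are in \cite{KPX}.

\subsection{The $p$-adic $L$-function}\label{s:L}

Let $g\in S_{2r+2}(\Gamma_0(N_g))$ be a newform with $N_g$ prime to $pd_K$. Assume that no inert prime divides $N_g$ twice, and fix an inert prime $\ell_0\mid N_g$. Let $B\supset K$ be the definite quaternion algebra ramified at the other inert primes of $N_g$, and at $\ell_0$ if parity requires it. Let $\pi$ be the Jacquet--Langlands transfer of $g$ to $G=B^\times/\QQ^\times$.

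Choose a root $\alpha$ of $X^2-a_p(g)X+p^{2r+1}$ with $v_p(\alpha)\leq r+\frac12$. Let $\eta$ be the character of $\QQ_p^\times$ with $\eta(p)=\alpha$ and $\eta(x)=x^r$ on units. We view it on extensions of $\QQ_p$ through the norm. Since $v_p(\alpha)<2r+1$, weak admissibility gives an exact sequence over $\QQ_p$
\begin{equation}\label{e:tri}
0\to\RR(\eta\chi)\to\DD(V_g)\to\RR(\eta^{-1})\to0,
\end{equation}
in which each map spans its $\Hom$ space.

Put $K_p=K\otimes\QQ_p$ and $\fo=\OO_K\otimes\ZZ_p$. Identify $B_p$ with $\End_{\QQ_p}(K_p)$, acting on the right. Let $I$ be the space of locally analytic functions $h$ on $K_p-\{0\}$ with $h(az)=\eta(a)^2h(z)$ for $a\in\QQ_p^\times$. The group $G(\QQ_p)$ acts by $(bh)(z)=\eta(\det b)^{-1}h(zb)$. The locally polynomial functions form the representation $\pi_p\otimes M$, and automorphic forms give an embedding
\[
J:\pi^p\otimes\pi_p\otimes M\to C(G(\QQ)\backslash G(\Af),L).
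\]
As $v_p(\alpha)<2r+1$, the theorem of Amice--V\'elu and Vishik extends $J$ continuously and equivariantly to $\pi^p\otimes I$ (see \cite{Em}). On each Banach space of functions of fixed radius of analyticity, its norm is bounded in terms of its values on finitely many locally polynomial functions.

For a continuous character $\psi$ of $\Gamma$, let $\varrho=\eta\psi_p$, a character of $K_p^\times$. Let $h_\psi\in I$ equal $\varrho$ on $\QQ_p^\times\fo^\times$ and $0$ elsewhere. For $\phi\in\pi^p$, put
\[
\mathcal L(\phi,\psi)=\int_{\sT(\QQ)\backslash\sT(\Af)}J(\phi\otimes h_\psi)(t)\,\psi(t)^{-1}dt .
\]
The integrand is locally constant, and $\mathcal L(\phi,\psi)$ is analytic in $\psi$.

For each place $w\nmid p$ of $K$, fix a geometric Frobenius lift $\mathsf F_w$, corresponding to a uniformizer $\varpi_w$. Call $\psi$ \emph{regular} for $g$ if the following hold.
\begin{itemize}
\item[(R1)] At each split place $w\mid\ell\mid N_g$, the operator $\mathsf F_w$ on $V_g\otimes\psi$ has neither $\ell$ nor $\ell^{-2}$ as an eigenvalue, and fixes no non-zero vector that is fixed by an open subgroup of inertia.
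\item[(R2)] At each place $v\mid p$, neither $\eta\psi_v$ nor $\eta\psi_v^{-1}$ is a monomial.
\end{itemize}
By purity these conditions hold for $\psi=\mathbf 1$. They persist under small perturbations of $\psi$, $\alpha$ and the local representations. At a non-split place $w\nmid p$, the character $\psi_w$ is trivial, so the last condition in (R1) holds there as well.

\begin{theorem}\label{t:zero}
Suppose that $\psi$ is regular for $g$ and that $\mathcal L(\phi,\psi)=0$ for all $\phi\in\pi^p$. Then, possibly after replacing $\alpha$ by $-\alpha$ when $a_p(g)=0$, there is a non-zero class in $H^1(K,V_g\otimes\psi)$, unramified outside $pN_g$, whose image in $H^1(K_v,\RR(\eta^{-1}\psi_v))$ vanishes for every $v\mid p$.
\end{theorem}

\subsection{Overconvergent forms on $U(2,2)$}

Let $\mathbf G=U(2,2)$ be the quasi-split unitary group of $K/\QQ$, with Siegel Levi subgroup $\GL_2(K)$. A $p$-adic form is a function on the Igusa tower, a $\GL_2(\fo)$-torsor over the ordinary locus. It has Fourier coefficients $a_\beta(\gamma,m)$, where $\beta\geq0$ is a Hermitian matrix, $\gamma\in\mathbf G(\Af^p)$ and $m\in\GL_2(\fo)$. We extend them to $m\in\GL_2(K_p)$ by the rule $a_\beta(k\gamma,km)=a_{k^*\beta k}(\gamma,m)$ for $k\in\GL_2(K)$.

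The Hodge--Tate map embeds the Igusa tower in the frame bundle of the Hodge bundle. A form is \emph{overconvergent} if it extends analytically to a strict neighbourhood of a tube around this image. It has weight $\kappa$ if the upper triangular subgroup of $\GL_2(\fo)$ acts by $\kappa$. It is cuspidal if its singular coefficients vanish. For $t=\mathrm{diag}(t_1,t_2)$ with $t_2,t_1/t_2\in\fo$, the operator $U_t$ replaces $a_\beta(\gamma,m)$ by
\begin{equation}\label{e:U}
\sum_{u\in\fo/(t_1/t_2)}a_\beta\big(\gamma,m\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)t\big)
\end{equation}
if $m^*\beta m$ is \emph{integral}, and by $0$ otherwise. Integral means that the diagonal entries lie in $\ZZ_p$ and the others in $d_K^{-1/2}\fo$.

For finitely many places $w\nmid p$ we also use the Hecke operator $u_w$ of $\mathrm{diag}(\varpi_w,1)\in\GL_2(K_w)$, at a deep principal level. By Casselman's theory we can normalize it so that its non-zero eigenvalues are the numbers $\xi(\varpi_w)|\varpi_w|^{1/2}$. Here $\xi$ runs over the characters of $K_w^\times$ in the normalized Jacquet module for the corresponding maximal parabolic subgroup.

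We use two results from the literature.

\begin{itemize}
\item[(E)] Finite slope overconvergent cusp forms vary, locally on weight space, in finite projective modules compatible with base change, and those of small slope and regular algebraic weight are classical. This is \cite[\S6]{BP} in degree zero, valid for every $p$ since $\mathbf G$ is quasi-split; see also \cite{AIP,Bra}. So each finite slope cuspidal eigenform gives a point of an equidimensional eigenvariety $\mathcal E$. Every irreducible component of $\mathcal E$ has an affinoid open in which classical cusp forms of arbitrarily regular weight are Zariski dense.

\item[(A)] Let $\Pi$ be generated by a holomorphic cusp form of sufficiently regular weight $\kappa(t)=\prod t_i^{l_i}\bar t_i^{\,l'_i}$. Then $\Pi$ is tempered. It has a semisimple Galois representation $\rho:G_K\to\GL_4(\bar L)$ with $\rho^c\simeq\rho^\vee(1)$ and Hodge--Tate weights $l_1>l_2-1>2-l_2'>1-l_1'$ at the given embedding. At every place, $\rho$ corresponds to the base change of $\Pi$ twisted by $|\cdot|^{1/2}$ \cite{Mok,Car}. If $\xi$ occurs in the above Jacquet module of a tempered representation, then $\xi=\xi_0|\cdot|^{(a-1)/2}$ for a summand $\xi_0\otimes S_a$ of its parameter \cite{MT,Moe}. In other words, $\xi$ occurs in the kernel of monodromy.
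\end{itemize}
The results on which \cite{Mok} was conditional are supplied by \cite{AGIKMS,HD}. By (E) and (A), the reduced eigenvariety carries a pseudocharacter, and each point $z$ has a semisimple representation $\rho_z$. Let $\boldsymbol\delta$ be the family of characters of $K_p^\times$ such that $\boldsymbol\delta(a)\chi(a)$ is the eigenvalue of $U_{\mathrm{diag}(a,a)}$.

\begin{lemma}\label{l:curve}
Let $x\in\mathcal E$ be a point at which the $u_w$ are non-zero. There are a smooth connected affinoid curve $\mathrm{Sp}\,A\to\mathcal E$ through $x$ and a representation $\rho$ over $A$ with the given pseudocharacter, generically a sum of absolutely irreducible representations, such that:
\begin{itemize}
\item[(a)] every generic constituent $\xi$ of dimension one satisfies $\xi\xi^c=\chi$;
\item[(b)] for each $w$, some non-zero vector is fixed by an open subgroup of inertia and has $\mathsf F_w$-eigenvalue $u_w$;
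\item[(c)] for $v\mid p$ there is a non-zero map $\RR_A(\boldsymbol\delta_v)\to\DD(\wedge^2\rho)$, and $\boldsymbol\delta/\boldsymbol\delta^c=\chi^{-2}\det\rho$ on $K_p^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider first a classical point of very regular weight and bounded slope at which the $u_w$ are non-zero. If $\xi$ is a character in $\rho_z$, then so is $\chi/\xi^c$. By purity they have the same Hodge--Tate weights, so they coincide. Property (b) is part of (A). For (c), the eigenvalue of $U_t$ is $\kappa(t)\xi_1(t_1)\xi_2(t_2)|t_1|^{1/2}|t_2|^{3/2}$, where $(\xi_1,\xi_2)$ occurs in the normalized Jacquet module of $\Pi_p$. So the smooth part of $\boldsymbol\delta$ is $\xi_1\xi_2|\cdot|$, and its weights $l_1+l_2-1$, $l_1'+l_2'-1$ are the largest weights of $\wedge^2\rho_z$. The Frobenius eigenvalues have widely separated valuations, so there is no monodromy. The eigenline of $\xi_1\xi_2|\cdot|$ then gives the required map.

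Now cover the normalization of a component through $x$ by connected affinoids. Each has a proper surjective cover carrying a genuine representation, which is generically a sum of absolutely irreducible ones and has semisimple fibres on a dense open set \cite[Lemma 7.8.11]{BC}. Conditions (b) and (c) on the fibres are closed and pass to semisimplifications. Condition (a) holds on a dense set of fibres if and only if it holds generically, and then it holds on a dense open set. So the three conditions propagate through overlapping affinoids. Take the normalization of a curve which passes through a point above $x$ and meets these dense open sets.
\end{proof}

We shall also need an inequality of Bernstein--Walsh type.

\begin{lemma}\label{l:BW}
Let $Y$ be an irreducible projective variety over $L$, $\mathcal M$ a line bundle with a model metric, and $\Omega\subset Y^{\rm an}$ a non-empty quasi-compact open subset. For each $\theta>1$ there is a strict neighbourhood $\Omega'$ of $\Omega$ such that $|s|_{\Omega'}\leq\theta^d|s|_\Omega$ for all $d\geq1$ and $s\in H^0(Y,\mathcal M^d)$.
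\end{lemma}

\begin{proof}
After an alteration, $Y$ has a projective strictly semistable model which defines the metric, and in which $\Omega$ comes from an open subset $\Omega_0$ of the special fibre. Let $a_i$ be the order of $s$ along the component $E_i$. The horizontal part of the divisor of $s$ has non-negative degree on $E_j$. This says that $\sum_{i\neq j}(a_i-a_j)\deg(E_i\cap E_j)\leq Cd$. Starting where $a_j$ is least and using connectedness, we get $|a_i-a_j|\leq C'd$ for all $i,j$. So the inequality holds wherever the local equations of the components disjoint from $\Omega_0$ have absolute value close enough to $1$.
\end{proof}

\subsection{The theta lift}

View $B$ as a Hermitian plane over $K$, acting on the right, with $\langle x,x\rangle$ the reduced norm $\mathrm n(x)$. Its unitary group is $\mathbf U=\{(b,t)\in B^\times\times K^\times:\mathrm n(b)=\mathrm n(t)\}/\QQ^\times$, acting by $x\mapsto bxt^{-1}$. The stabilizer of $1$ is $\sT$. Let $\omega$ be the Weil representation of $\mathbf U\times\mathbf G$ with trivial splitting characters.

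The surjective $K_p$-linear forms $\lambda$ on $B_p$ with isotropic kernel are the maps $x\mapsto a\cdot zx$, with $a\in K_p^\times$ and $z\in K_p-\{0\}$. Regard $h\in I$ as a function of $\lambda$, with value $\varrho(a)h(z)$. Then $\mathbf U(\QQ_p)$ acts on $I$, and
\[
J_\psi(\phi\otimes h)(b,t)=J(\phi\otimes h)(b)\,\psi(t)^{-1}
\]
is equivariant.

Let $\Lambda$ be a lattice in the $\mathbf U(\QQ_p)$-orbit of $\Lambda_0=\End_{\ZZ_p}(\fo)$, and let $x=(x_1,x_2)\in B_p^2$. Define $\mathcal F_\Lambda(x)\in I$ to have the value $\varrho(\lambda(x_1))$ if $x\in\Lambda^2$ and $\lambda(x_1)$ generates $\lambda(\Lambda)$, and the value $0$ otherwise. For a Schwartz function $\Phi$ on $B^2\otimes\Af^p$ and $\phi\in\pi^p$, put
\begin{equation}\label{e:theta}
a_\beta(\gamma,m)=\chi(\det m)\int\limits_{\mathbf U(\QQ)\backslash\mathbf U(\Af)}\ \sum_{\substack{x\in B^2\\ \langle x,x\rangle=\beta}}(\omega(\gamma)\Phi)(k^{-1}x)\,J_\psi\big(\phi\otimes\mathcal F_{\Lambda_0}(k_p^{-1}xm)\big)(k)\,dk .
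\end{equation}
The integrand is invariant under an open subgroup, so this is a finite sum.

\begin{proposition}\label{p:theta}
The numbers \eqref{e:theta} are the Fourier coefficients of an overconvergent form $\Theta(\Phi,\phi)$, and these forms are not all zero. If $\mathcal L(\cdot,\psi)=0$, they are cuspidal, and $U_t$ acts on them by $\varrho(t_1)\chi(t_1t_2)$.
\end{proposition}

\begin{proof}
\emph{Overconvergence.} By weak approximation we may take representatives $k$ with $k_p=1$. For $m\in\GL_2(\fo)$, the series is then a finite sum of theta series over $\Lambda_0^2$ with weight function $P((xm)_1)$. Here $P(y)$ is the value of a continuous functional on the function of a primitive vector $z$ which equals $\varrho(zy)$ if $zy\in\fo^\times$, and $0$ otherwise.

On a coset $y_0+p^j\Lambda_0$, expand $\varrho(zy)$ in powers of $z(y-y_0)/zy_0$ and its conjugate. This gives $P=\sum_dP_d$, where $P_d$ lies in the span of the polynomials $\lambda(y)^a\overline{\lambda(y)}{}^{\,a'}$ with $a+a'\leq d$. The functions of $z$ which occur have a fixed radius of analyticity. So for large $j$ we have $|P_d|\leq Cp^{-d}$ on $y_0+p^j\Lambda_0\otimes\OO_{\mathbb C_p}$.

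As $\lambda$ is isotropic, $P_d(x_1)$ is pluriharmonic. Its theta series over the coset is therefore a sum of classical vector-valued holomorphic forms, of level independent of $d$. It is a function $\Theta_d$ on the frame bundle, polynomial of degree at most $d+4$ in the fibres. Its Fourier expansion at a frame $m'$ close to $m$ is obtained by evaluating the polynomial at $xm'$. By the $q$-expansion principle, $|\Theta_d|\leq Cp^{-d}$ on a fixed tube around the Igusa tower. (On components of the ordinary locus without cusps, if any, we take the zero form; their union is Hecke-stable.) Lemma \ref{l:BW}, applied to the projective closure of the frame bundle, shows that $\sum\Theta_d$ converges on a strict neighbourhood.

\emph{Singular coefficients.} For $\beta=0$ the coefficient is zero. If $\beta$ has rank one, the solutions $x$ form at most one $\mathbf U(\QQ)$-orbit, and after a rational similitude we may assume $x\in K^2$. Unfolding expresses the coefficient through $\sT$-periods of the functions $J_\psi(\phi'\otimes\mathcal F_\Lambda(xm))$. Now $\mathcal F_\Lambda(xm)$ is a multiple of the restriction of $\varrho$ to a compact open subset of $\sT(\QQ_p)$. The period of such a restriction is an additive and translation-invariant function of the subset. Hence it is a multiple of $\mathcal L(\phi',\psi)$, which proves the assertion on cuspidality.

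\emph{Non-singular coefficients.} Let $x$ be a basis of $B_p$. Let $\mathcal F(x)\in I$ have the value $\varrho(\lambda(x_1))$ if $\lambda(x_1)\in K_p^\times$ and $\lambda(x_2)\in\lambda(x_1)\fo$, and the value $0$ otherwise. We claim that $\sum_\Lambda\mathcal F_\Lambda(x)$ equals $\mathcal F(x)$ if $\langle x,x\rangle$ is integral, and $0$ otherwise.

To see this, scale $\lambda$ so that $\lambda(x_1)=1$, and write $\lambda=d_K^{1/2}\langle x_0,\cdot\rangle$ with $x_0$ isotropic. Our lattices are self-dual for $d_K^{1/2}\langle\,,\rangle$, so the only one which can contribute is $\fo x_0+\fo x_1$. It is isometric to $\Lambda_0$ exactly when $\langle x_1,x_1\rangle\in\ZZ_p$. It then contains $x_2$ exactly when $\lambda(x_2)$ and $d_K^{1/2}\langle x_1,x_2\rangle$ lie in $\fo$. This proves the claim.

Consequently, if $\beta=\langle x,x\rangle$ is non-singular and $m^*\beta m$ is integral, then up to a fixed volume
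\[
a_\beta(\gamma,m)=\chi(\det m)\int_{\mathbf U(\Af^p)}(\omega(\gamma)\Phi)(k^{-1}x)\,J_\psi(\phi\otimes\mathcal F(xm))(k)\,dk,
\]
and the other non-singular coefficients vanish. The definition of $\mathcal F$ gives $\sum_u\mathcal F\big(x\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)t\big)=\varrho(t_1)\mathcal F(x)$. With \eqref{e:U}, this yields the eigenvalue of $U_t$.

\emph{Non-vanishing.} Suppose that all these coefficients vanish. Taking $\Phi$ with small support, and using the density of $G(\QQ)G(\Af^p)$ in $G(\Af)$, we find that every $\mathcal F(x)$ lies in the closed $G(\QQ_p)$-stable subspace $I_0=\{h:J(\pi^p\otimes h)=0\}$. Take $x=(1,p^{-j}y)$, where $y$ has rank one and kills $1\in K_p$. The functions $\mathcal F(x)$ are then the restrictions of $\varrho$ to shrinking discs about a point of $\mathbb P^1(\QQ_p)$. After dilating them to a fixed disc, suitable multiples converge to a non-zero locally polynomial function. This lies in $I_0$, contradicting the injectivity of $J$ on such functions.
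\end{proof}

\subsection{Construction of the Selmer class}

\begin{proof}[Proof of Theorem \ref{t:zero}]
Let $\phi$ run over an irreducible constituent of $\pi^p\otimes\psi^{-1}$, restricted to $\mathbf U(\Af^p)$, whose lift is non-zero. By Howe duality \cite{GT,Min}, the admissible representation spanned by the $\Theta(\Phi,\phi)$ has the product $\otimes\theta_\ell$ of the local theta lifts as a quotient.

For split $\ell$, the representation $\theta_\ell$ is a quotient of the one induced from $\pi_\ell\psi_w$ and the trivial representation of $\GL_2$ \cite{Min}. If $\ell\nmid N_g$ it is spherical, with the Satake parameter of $V'\oplus1\oplus\chi$, where $V'=V_g\otimes\psi$. If $\ell\mid N_g$, then by (R1) the cuspidal support of $\pi_\ell\psi_w$ avoids $|\cdot|^{\pm3/2}$, so the induced representation is irreducible \cite{BLM}.

For non-split $\ell\nmid p\ell_0$, the representation $\pi_\ell$ is spherical or an unramified character, so it has a non-zero $\sT$-invariant functional. Hence the local lift $\theta'_\ell$ to $U(1,1)$ is non-zero. Then $\theta_\ell$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\theta_\ell'$ \cite[Theorem 4.3]{AG}.

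Thus $|\cdot|_w^{-1/2}$ occurs in the Jacquet module at each place $w\nmid p\ell_0$ where $K$ or $\theta_\ell$ ramifies. By Proposition \ref{p:theta} we obtain a point $x\in\mathcal E$ with
\[
\rho_x=V'\oplus1\oplus\chi,\qquad u_w(x)=1\text{ at these places},\qquad\boldsymbol\delta_x=\delta:=\eta\chi\psi_p .
\]
Take $\rho$ as in Lemma \ref{l:curve}. By (a), the generic constituent whose reduction contains $1$ is not a character. The three constituents of $\rho_x$ are irreducible and distinct. So Ribet's lemma gives a stable lattice whose reduction $\bar\rho$ at $x$ has a non-split quotient
\[
0\to V'\to E\to1\to0\qquad\text{or}\qquad0\to\chi\to E\to1\to0.
\]

Fix $v\mid p$. The constituents of $\wedge^2\bar\rho$ are $V'$, $V'(1)$, $\chi$ and $\chi\psi^2$. By (R2) and purity, only $V'$ receives a non-zero map from $\RR(\delta)$. So, for any lattice in $\wedge^2\rho$, the reductions of the maps in (c) form a non-zero subspace $\mathcal J$ of $\Hom(\RR(\delta),\DD(V'))$.

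We claim that $\mathcal J$ contains the twist $j$ of the inclusion in \eqref{e:tri}, for $\alpha$ or, if $a_p(g)=0$, for $-\alpha$. The $\Hom$ space is a line unless $p$ is inert and $a_p(g)=0$. In that case it is the sum of the lines for $\alpha$ and $-\alpha$, which are the two eigenlines of $\Gal(K_v/\QQ_p)$. It suffices to show that $\mathcal J$ is stable under this group.

The subspace $\mathcal J$ does not depend on the lattice. Indeed, it is unchanged by an inclusion of lattices whose cokernel does not involve $V'$. If the cokernel is $V'$, multiply the larger lattice by a uniformizer at $x$ to obtain an inclusion of the first kind. Now $(\wedge^2\rho)^c\simeq\wedge^2\rho\otimes\chi^2(\det\rho)^{-1}$, and by (c) this is compatible with $\boldsymbol\delta$. By Schur's lemma it induces a multiple of the canonical isomorphism $V'^c\simeq V'\otimes\psi^{-2}$. This gives the stability, and the claim.

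Suppose that $E$ is an extension of $1$ by $\chi$, so that $\bar\rho/V'=E$. Then $j$ lifts to a map $\RR(\delta)\to\DD(V'\otimes E)$. Its image in $\mathrm{coker}(j)\otimes\DD(E)$ lies in $\mathrm{coker}(j)(1)$, and is zero by purity. The lift therefore lands in $\RR(\delta)\otimes\DD(E)$, and splits $E$ at $v$.

At a bad place $w\nmid p\ell_0$, property (b) gives a non-zero vector of $\bar\rho$ fixed by $\mathsf F_w$ and by an open subgroup of inertia. By (R1) it has non-zero image in $E$, and this image is not in $\chi$. So $E$ is unramified at $w$. By Kummer theory, the class of $E$ lies in $\OO_K[1/p\ell_0]^\times\otimes L$. It is trivial above $p$, so it is a multiple of the class of $\ell_0$, and this multiple is zero since $\log_p\ell_0\neq0$. This is a contradiction.

Hence $E$ is a non-split extension of $1$ by $V'$. The map $j$ lifts to $\DD(\wedge^2E)=\DD(E)^\vee\otimes\det V'$. Dually, the projection $\DD(V')\to\RR(\eta^{-1}\psi_v)$ extends to $\DD(E)$, which is the required condition at $v$. Finally, $E$ is unramified at the split places outside $pN_g$, and the local cohomology of $V'$ vanishes at the non-split places outside $p$.
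\end{proof}

\section{Main result}

We return to $f$ and to the chain $\fQ$ of Proposition \ref{p:chain}. Let $g_n$ be the newforms of Proposition \ref{p:lift}. The trace of crystalline Frobenius is analytic on crystalline deformation spaces \cite{Kis}, so $a_p(g_n)\to a_p(f)$. Choose roots $\alpha_n$ as in \S\ref{s:L}. They lie in a fixed finite extension of $\QQ_p$ and converge to such a root for $f$.

\begin{lemma}\label{l:nozero}
There is no sequence of $L$-valued characters $\psi_n\to\mathbf 1$ of $\Gamma$ such that the functional $\mathcal L(\cdot,\psi_n)$ of $g_n$ vanishes for most $n$.
\end{lemma}

\begin{proof}
Otherwise $\psi_n$ is regular for $g_n$ for most $n$. Theorem \ref{t:zero} and Shapiro's lemma give non-torsion classes $x_n\in H^1(\QQ,T_n\otimes\Ind\psi_n)$, which we scale to be indivisible modulo torsion. Their limit $x\in\HH^1(V^+\oplus V^-)$ is non-zero. Indeed, if it were zero, a fixed multiple of $x_n$ would be divisible by arbitrarily large powers of $p$.

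At $\fq\in\fQ$, the argument of Proposition \ref{p:kol}, applied to $T_n$, shows that $x$ satisfies the conditions of $\Sel^\pm(\fQ^\pm)$.

At $p$, regard $x_n$ as an extension $E_n$ of $\Ind\psi_n^{-1}$ by $V_{g_n}$ over $\QQ_p$. There is a non-zero map $\DD(E_n)\to\RR(\eta_n^{-1})$. This condition is closed on the product of the framed deformation space and the space of characters. So the limit $E$ has a non-zero map $\DD(E)\to\RR(\eta^{-1})$, where $\eta$ belongs to a root for $f$ of valuation at most $r+\frac12$. By purity this map is non-zero on $\DD(V)$, so it extends the projection in \eqref{e:tri}. Hence, over $K_v$, the class $x$ comes from $H^1(\RR(\eta\chi))$. As $\eta\chi$ has positive Hodge--Tate weight, $x$ is de Rham, and therefore crystalline.

Thus $x\in\Sel^+(\fQ^+)\oplus\Sel^-(\fQ^-)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{p:key}
The chain $\fQ$ is odd, and $y_\fQ(1,\mathbf 1)\neq0$.
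\end{proposition}

\begin{proof}
Take $\ell_0\mid\fQ_n$. If $\fQ$ were even, the algebra $B$ attached to $g_n$ would split at $\ell_0$. By Tunnell's theorem, an unramified twist of the Steinberg representation of $\mathrm{PGL}_2(\QQ_{\ell_0})$ has no functional invariant under the unramified torus. So $\mathcal L(\cdot,\mathbf 1)=0$, contradicting Lemma \ref{l:nozero}. Hence $\fQ$ is odd, and $B=B_{\fQ_n}$.

Let $\mathcal L_n(\psi)$ be the $p$-adic $L$-function of the integral new vector $\tilde\phi_n$. Realize the local components at $p$ of all the $g_n$ on the space of locally constant functions on $\mathbb P^1(\QQ_p)$, with spherical vector $1$. They converge to the local component of $f$, which is irreducible and so is spanned by the translates of $1$. Hence each fixed function is a combination of fixed translates of $1$, with coefficients converging in $n$. It follows that the $\mathcal L_n$ are uniformly bounded on every closed disc of characters. They therefore converge, uniformly on such discs, to an analytic function $\mathcal L_\infty$.

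For the same reason, if $\psi$ has finite order, the $\psi$-periods of $\tilde\phi_n$ converge to a $(\sT(\QQ_p),\psi)$-equivariant functional $\Lambda_\psi$ on the local component of $f$. Up to a fixed non-zero constant, its value on the translate $b\cdot1$ is $y_\fQ(b,\psi)$. Its value on the smooth factor of $h_\psi$ is $\mathcal L_\infty(\psi)$.

If $\Lambda_\psi\neq0$, this last value is non-zero. Indeed, $h_\psi$ spans the $\psi$-coinvariants of the functions supported on the open $\sT$-orbit. When $p$ splits, the two remaining points carry non-unitary characters of $\sT(\QQ_p)$, so they support no such functional. As $y_\fQ(b_0,\psi_0)\neq0$, we conclude that $\mathcal L_\infty(\psi_0)\neq0$.

Suppose that $y_\fQ(1,\mathbf 1)=0$. For unramified characters, new vectors are test vectors for the toric functionals, which are unique up to scalars. This is \cite{GP} at non-split places, and the theory of the Hecke integral at split places. So $\Lambda_{\mathbf 1}=0$ and $\mathcal L_\infty(\mathbf 1)=0$. Since $\mathcal L_\infty$ is not identically zero, the Weierstrass preparation theorem gives zeros $\psi_n\to\mathbf 1$ of $\mathcal L_n$, of bounded degree over $L$. Enlarge $L$ to contain them. By the test vector property away from $p$, the whole functional $\mathcal L(\cdot,\psi_n)$ vanishes. This contradicts Lemma \ref{l:nozero}.
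\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{p:key} and \ref{p:desc} show that $\nu$ is finite. The rest is Kolyvagin's argument. By \eqref{e:nu2} there is $\fm$ with $|\fm|=\nu$ and $\kappa(\fm)\neq0$. This class has sign $\varepsilon_\nu$. By Lemma \ref{l:base}, $\Sel^{-\varepsilon_\nu}(\fm)=0$, and there is $\fl$ such that $\kappa(\fm\fl)$ has non-zero localization at every element of $\fm\fl$. The same lemma applied to $\kappa(\fm\fl)$ gives $\Sel^{\varepsilon_\nu}(\fm\fl)=0$. By Lemma \ref{l:step},
\[
\dim\Sel^{-\varepsilon_\nu}\leq\nu,\qquad\dim\Sel^{-\varepsilon_\nu}\equiv\nu\pmod2,\qquad\dim\Sel^{\varepsilon_\nu}\leq\nu+1.
\]

For $\mathfrak v\in\fm\fl$, consider the class $\kappa(\fm\fl/\mathfrak v)$. By \eqref{e:fs} and the minimality of $\nu$, it is unramified at each element of $\fm\fl/\mathfrak v$. It is also transverse there, so these localizations vanish and the class lies in $\Sel^{\varepsilon_\nu}$. By \eqref{e:fs} again, its localization at $\mathfrak v$ is non-zero. These $\nu+1$ classes are therefore linearly independent, and they form a basis of $\Sel^{\varepsilon_\nu}$.
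\end{proof}

\end{document}
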